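\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\D}{\mathcal D}\newcommand{\DD}{\mathbf D}
\newcommand{\OO}{\mathcal O}\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\F}{\mathcal F}\newcommand{\LL}{\mathcal L}\newcommand{\M}{\mathcal M}
\newcommand{\cC}{\mathcal C}\newcommand{\K}{\mathcal K}
\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

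\begin{document}
\title{Moduli of holonomic $\D$-modules\\ with arbitrary irregular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct quasi-projective coarse moduli schemes for holonomic
$\D$-modules with a level structure (``pre-$\D$-modules'') on a nonsingular
complex projective variety. The modules need not be regular, their irregular
types may vary, and the characteristic variety is arbitrary. The level
structure is a lattice on one algebraic curve, and every holonomic module has
a semistable one. Using a boundedness theorem of Mochizuki, we show that
finitely many of these schemes contain all modules with a given characteristic
cycle. Once the formal type is fixed, neither level structure nor stability is
needed, and the semisimple modules are the points of a quasi-projective coarse
moduli variety.
\end{abstract}

\tableofcontents

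\section{Introduction}

Moduli of holonomic $\D$-modules on a nonsingular complex projective variety
$X$ have been built in stages. Simpson [S] treated the $\OO$-coherent modules,
Nitsure [N1] logarithmic connections, and Nitsure and Sabbah [N-S] regular
holonomic modules with singularities on a smooth divisor. The main theorem of
Nitsure [N2] covers regular holonomic modules with normal crossing
singularities. It gives a quasi-projective coarse moduli scheme for semistable
pre-$\D$-modules, which are such modules with an $\OO$-coherent level
structure. The semistability condition was relaxed in [N3].

Perverse sheaves have moduli for arbitrary stratifications ([G-M-V], [H-P-T],
[La]), but they correspond to regular modules only. Irregular connections have
moduli on curves (see for example [I-S]). In higher dimension, moduli of finite
type for connections of bounded irregularity were expected by Esnault and
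Langer (see [H-T]). Mochizuki [Mo2] has recently proved that these connections,
and also the holonomic modules with bounded characteristic cycle, form bounded
families.

Here we remove both regularity and normal crossings from the existence theorem
of [N2]. Let $\Lambda\subset T^*X$ be any closed conic lagrangian subset, and
let $\Hol(\Lambda)$ be the category of {\sl all} holonomic $\D_X$-modules with
characteristic variety in $\Lambda$. Each nonzero module has a {\bf degree}
$r$, a positive integer which is linear in its characteristic cycle. We prove
the following.

(A) Semistable pre-$\D$-modules on $(X,\Lambda)$ with given numerical data have
a quasi-projective coarse moduli scheme. Its points are the S-equivalence
classes, and the stable objects form an open subscheme (Theorem \ref{main}).
The numerical data include a bound on an integer called the height, and every
family has finite height.

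(B) Every module in $\Hol(\Lambda)$ underlies a semistable pre-$\D$-module,
which is stable if the module is simple. Finitely many of the schemes in (A)
account for all modules of degree $r$ (Theorem \ref{second}).

(C) The modules of a fixed formal type, without level structure or stability
condition, have a quasi-projective coarse moduli variety whose points are the
semisimple modules (Theorem \ref{second}).

The preprint [Mo2] is used only for the finiteness in (B), and through it in
(C). Statement (A) allows nonreduced parameter schemes, while (C) is proved for
reduced ones. The formal type is measured along an auxiliary curve. Our level
structure differs from that of [N2] even in the normal crossing case, and we do
not study a Riemann--Hilbert morphism.

In section 2 we turn a holonomic module into a connection on an open subset of
the space of cubic forms. This is the Fourier--Radon transform of Brylinski
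[B], in a twisted form as in [D-E]. Cubics are used because then every nonzero
module has a transform of positive rank.

In section 3 we restrict the connection to one curve of large degree, and
define a pre-$\D$-module by a lattice on a cover of this curve.

Section 4 is the main step. We recover the $\D$-module from its connection on
the curve, over any base. We also show that the connections so obtained form an
increasing union of closed subschemes in any family. The tool is a count of
jets along a curve with ample normal bundle, in the tradition of Hartshorne,
Bost and Bogomolov--McQuillan (see [B-C]). We organize it like Fontaine's
formalism of admissible representations. A related Lefschetz theorem on
surfaces is proved by other means in [H-T].

In section 5 we form the quotient, following [S] and [N2].

In section 6 we prove (B) and (C). We use Deligne--Malgrange lattices on a
ramified cover, which as usual takes the place of parabolic weights.

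\section{Preliminaries on the twisted Radon transform}

Schemes are of finite type over $\C$, points are closed, and $A$ denotes a
finitely generated $\C$-algebra. Standard facts on $\D$-modules can be found in
[H-T-T]. We often use {\bf generic freeness}: if $A$ is a domain and $N$ is a
finitely generated $\D(Z)\otimes A$-module with a good filtration, where $Z$ is
smooth and affine, then $\gr N$ and $N$ become free over $A$ after inverting
one nonzero element.

\subsection{Basic definitions}

Fix an embedding $X\subset\PP^n$ with $n\ge1$. Let $Y$ be the vector space of
cubic forms on $\C^{n+1}$, with coordinates $y_1,\dots,y_\ell$, and let $V$ be
its dual. The Weyl algebra $\DD=\C\langle y,\partial\rangle$ is the ring of
differential operators on $Y$. It is also the ring of differential operators on
$V=\Spec\C[\partial]$. Let $I\subset\C[\partial]$ be the homogeneous ideal of
$X$ in the cubic Veronese embedding $X\subset\PP(V)$, and put
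$\epsilon=\sum y_i\partial_i$.

An element of a module over $\DD_A=\DD\otimes A$ has {\bf size} $\le m$ if it
is killed by $I^m$ and by $\prod_{|j|\le m}(\epsilon-\frac13-j)$. The operators
$y_i$ and $\partial_i$ raise the size by at most one. Let $\cC_A$ be the
category of $\DD_A$-modules in which every element has finite size. It is
closed under subquotients, and its objects are graded by the eigenvalues of
$\epsilon$.

\begin{lemma}
There is an equivalence $M\mapsto N(M)$ from quasi-coherent
$\D_X\otimes A$-modules to $\cC_A$. It commutes with tensor products over $A$,
and it preserves and reflects finite generation and flatness over $A$.
\end{lemma}

\begin{proof}
Let $A=\C$. The Euler operator of $V$ is $-\epsilon-\ell$, and it has integer
eigenvalues on modules supported at the origin. So restriction to $V-\{0\}$
identifies the modules on which $\epsilon$ is semisimple with eigenvalues in
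$\frac13+\Z$ with the $\D$-modules on $\PP(V)$ twisted by $\OO(-\frac13)$. By
Kashiwara's equivalence, $\cC_\C$ is the category of $\D$-modules on $X$ with
the restricted twist. This twist is integral, as $\OO_{\PP(V)}(1)$ restricts to
$\OO_X(3)$, and it is removed by tensoring with a line bundle. For general $A$,
pass to objects with an action of $A$. The remaining assertions are categorical.
\end{proof}

\subsection{Degree and singular locus}

\begin{proposition}\label{positive}
(1) Every object of $\cC_\C$ is torsion free over $\C[y]$.

(2) For an irreducible closed $S\subset X$, the cone $\Delta_S\subset Y$ over
the projective dual of $S\subset\PP(V)$ is a hypersurface. There are integers
$r_S\ge1$ with the following property. If $M$ is holonomic with characteristic
cycle $\sum m_S[T^*_SX]$, then $N(M)$ has characteristic cycle
$$r\,[T^*_YY]+\sum m_S\,[T^*_{\Delta_S}Y],\qquad r=\sum m_Sr_S .$$
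Conversely, if $N(M)$ is holonomic then so is $M$.
\end{proposition}

\begin{proof}
Let $M\ne0$ be coherent, and choose homogeneous generators of $N=N(M)$. They
define good filtrations by the degree in $\partial$ and by the degree in $y$,
which, suitably normalized, differ on each eigenspace of $\epsilon$ by a shift.
So one bigraded module $\gr N$ on $V\times Y$ computes the characteristic cycle
both on $V$ and on $Y$.

Regard $M$ as a module on $\PP^n$. A component of its characteristic variety
lifts to a biconic subvariety $\Xi$ of $T^*(\C^{n+1}-0)$, of codimension
$c\le n+1$. The class of $\Xi$ for the two scaling actions is
$$\sum_j\gamma_j\,a^{c-j}b^j\in\Z[a,b]/(a^{n+1}),$$
where the $\gamma_j$ with $c-j\le n$ are nonnegative and not all zero. Indeed
they are the bidegrees of a subvariety of $\PP^n\times\PP^n$, unless $\Xi$ is
the zero section, whose class is $b^{n+1}$.

Over $V-\{0\}$, the corresponding component of the support of $\gr N$ has the
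same multiplicity. It consists of the pairs $(v^3,P)$ with $(v,dP_v)\in\Xi$.
The map $(v,P)\mapsto(v,dP_v)$ is a surjection of vector bundles. So these
pairs define a subvariety $\Xi'\subset\PP^n\times\PP(Y)$ of class
$$\sum_j\gamma_j\,\xi^{c-j}(\eta+2\xi)^j,$$
where $\xi,\eta$ are the hyperplane classes. If $c\le n$, the coefficient of
$\xi^c$ is positive, so $\Xi'$ dominates $\PP(Y)$. In this case $N$ is neither
torsion nor holonomic.

Now let $M$ be holonomic. Then $c=n+1$, and $\Xi'$ is the conormal variety of
some $S\subset\PP(V)$. For $1\le i\le\ell-1$ its bidegrees in
$\PP(V)\times\PP(Y)$ are
$$c_i(S)=\Xi'\cdot(3\xi)^{i-1}\eta^{\ell-1-i}
=\sum_{j\ge1}\gamma_j\binom ji2^{j-i}3^{i-1}.$$
As $c_1(S)>0$, the dual variety is a hypersurface. By biduality, $\Xi'$ is its
conormal variety. The only other possible component of the support of $\gr N$
is $\{0\}\times Y$, whose multiplicity is the rank $r$ of $N$. Thus $\gr N$ has
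multidegree $\sum c_ia^{\ell-i}b^i$, where $c_0=r$, $c_\ell=0$, and otherwise
$c_i=\sum m_Sc_i(S)$.

We claim that $\sum(-1)^ic_i=0$. Let $K(s,t)$ be the numerator of the bigraded
Hilbert series of $\gr N$. The multidegree is the lowest homogeneous part of
$K(1-a,1-b)$ ([M-S], chapter 8). Lift a finite bigraded free resolution of
$\gr N$ to a graded free resolution of $N$, and tensor it with the right module
$\DD/\sum\partial_i\DD=\C[y]$. The result computes the de Rham cohomology of
$N$, and its graded Euler characteristic is $K(t^{-1},t)/(1-t)^\ell$. This
cohomology vanishes, because the Lie derivative along $\epsilon$ is both
invertible and homotopic to zero. So $K(t^{-1},t)=0$, and the claim follows.

The claim gives $r=\sum m_Sr_S$, with
$$r_S=\sum_{j\ge1}\gamma_j\,\frac{2^j-(-1)^j}3\ \ge1 .$$
This proves (2). It also shows that no nonzero finitely generated object of
$\cC_\C$ is torsion, which gives (1).
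\end{proof}

We call $r$ the {\bf degree} of $M$. Fix $\Lambda\neq\emptyset$. Let $\Delta$
be the union of the $\Delta_S$ with $T^*_SX\subset\Lambda$, let $f$ be its
reduced equation, and put $U=Y-\Delta$. By biduality, a holonomic $M$ lies in
$\Hol(\Lambda)$ if and only if all singular hypersurfaces of $N(M)$ lie in
$\Delta$.

\begin{lemma}\label{faithful}
Let $u\in Y$ and $\Oh=A[[y-u]]$. The exact functor
$N\mapsto N\otimes_{A[y]}\Oh$ kills no nonzero object of $\cC_A$.
\end{lemma}

\begin{proof}
By exactness we may take $N$ simple. It has countable dimension over $\C$, so
$A$ acts through a point. By Proposition \ref{positive}(1), $N$ contains a copy
of $\C[y]$.
\end{proof}

\subsection{Families}

\begin{definition}
A {\bf family} of degree $r$ over a scheme $T$ is a coherent
$\D_{X\times T/T}$-module, flat over $T$, whose fibres lie in $\Hol(\Lambda)$
and have degree $r$.
\end{definition}

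Fix $r\ge1$. Let $\PP^\ell=Y\cup H$ be the projective closure of $Y$, and put
$$\Theta=r\overline\Delta+H,\qquad \delta=\deg\Theta\ge2 .$$

\begin{lemma}\label{growth}
Let $M$ be a family of degree $\rho\le r$ over $\Spec A$, and put
$R=\OO(U)\otimes A$. Then $E=N(M)[1/f]$ is a locally free $R$-module of rank
$\rho$. For each $e\in E$ and $\phi\in\Hom_R(E,R)$ there is an $m$ such that
$\phi(\partial^\alpha e)$ has poles bounded by $(m+|\alpha|)\Theta$ for all
$\alpha$.
\end{lemma}

\begin{proof}
Write $N=N(M)$, and let $\p$ be a prime of $A$. After inverting an element
outside $\p$, the module $\gr(N/\p N)$ is flat over $A/\p$, so its fibres give
the characteristic cycles of the fibres of $N$. Hence $E/\p E$ becomes
coherent, and locally free of rank $\rho$. Moreover the multiplicities of
$N\otimes k(\p)$ are those of a general closed fibre, so they are at most $r$.

Since $E$ is flat over $A$, its derived fibre at each prime $\q$ of $R$ is a
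vector space of dimension $\rho$ in degree zero. As $R$ is noetherian, $E$ is
flat over $R$. For a map $\psi:R^\rho\to E$, consider the set of $\q$ at which
$\psi\otimes k(\q)$ is bijective. It is constructible by the first paragraph.
It is stable under generization, since the pullback of $E$ to a discrete
valuation ring is torsion free. So it is open. On it all derived fibres of the
cone of $\psi$ vanish, so $\psi$ is an isomorphism there. These open sets cover
$\Spec R$.

Both $e$ and $\phi$ are finite sums of homogeneous terms, so the poles along
$H$ are bounded independently of $\alpha$. The bound along $\Delta$ may be
checked after embedding $A$ in a finite product of Artin rings $A_\p/\p^k$, and
then at the generic points of $\Delta$. At such a point it suffices to find a
finitely generated $\OO$-submodule $L$ with $L[1/f]=E$ which is stable under
all $f^r\partial_i$. For then each $f^{-j}L$ is stable too, and it is preserved
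by $f^{r|\alpha|}\partial^\alpha$ by induction on $|\alpha|$.

Over $k(\p)$, take for $L$ a high step $F_p$ of a good filtration. The length
of $F_{p+1}/F_p$ at our point is the multiplicity, so $f^rF_{p+1}\subset F_p$.
Over $A_\p/\p^k$, the module $E$ is a successive extension of copies of
$E\otimes k(\p)$. The existence of $L$ passes to extensions: lift generators of
a stable lattice of the quotient, and add $f^{-j}$ times a stable lattice of
the submodule, with $j$ large.
\end{proof}

\section{Pre-$\D$-modules on $(X,\Lambda)$}

We first choose the curve, and then define the level structure on it.

\subsection{The curve}

Choose $d>\delta+1$ so large that
\begin{equation}\label{kappa}
\kappa=\Bigl(\frac d{d-\delta-1}\Bigr)^{\ell-1}
\quad\text{satisfies}\quad r(\kappa-1)<\frac1\delta .
\end{equation}
Let $C\subset\PP^\ell$ be a smooth complete intersection of $\ell-1$
hypersurfaces of degree $d$, transversal to $H$ and not contained in
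$\overline\Delta$. Put $C^\circ=C\cap U$ and $D=\Theta|_C$, and fix a point
$u\in C^\circ$. For a family $M$ of degree at most $r$ over $T$, put
$$F(M)=N(M)[1/f]\,\big|_{C^\circ\times T}.$$
By Lemma \ref{growth} this is a vector bundle with a connection relative to
$T$. The functor $F$ is exact and commutes with base change.

\subsection{Definition}

A {\bf level} $(\pi,k)$ consists of an integer $k\ge1$ and a connected Galois
cover $\pi:C'\to C$ of smooth curves which is \'etale over $C^\circ$. We write
$\Pi$ for its group and $D'$ for the reduced inverse image of $D$.

\begin{definition}
A {\bf pre-$\D$-module} of degree $r$ and level $(\pi,k)$ is a pair $(M,\LL)$.
Here $M\in\Hol(\Lambda)$ has degree $r$, and $\LL$ is a $\Pi$-equivariant
vector bundle on $C'$ extending $\pi^*F(M)$, such that
$$\nabla\LL\subset\LL\otimes\omega_{C'}(kD').$$
A {\bf family} of these over $T$ is a family $M$ together with such a vector
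bundle on $C'\times T$.
\end{definition}

Only the order of the poles is bounded, so irregular types may vary and
degenerate in a family. A submodule $M'\subset M$ defines a
{\bf sub pre-$\D$-module}, with lattice $\LL'=\LL\cap\pi^*F(M')$, and a
quotient, with lattice $\LL/\LL'$.

\section{From pre-$\D$-modules to $\D$-modules}

We show that the $\OO$-coherent object $(\LL,\nabla)$ determines $M$, and we
describe the objects which occur. In this section $\F$ is a vector bundle of
rank at most $r$ on $C\times\Spec A$, with a relative connection on its
restriction $F$ to $C^\circ\times\Spec A$. We write $W$ for its fibre at $u$,
and $\Oh=A[[y-u]]$.

\subsection{Jets along the curve}

For an $A$-module $G$, let $(F\otimes G)^\natural$ be the set of systems
$e=(e_\alpha)_{\alpha\in\mathbb N^\ell}$ of sections of $F\otimes_AG$ such that
\begin{equation}\label{chain}
\nabla e_\alpha=\sum_ie_{\alpha+1_i}\,dy_i .
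\end{equation}
One should think of $e_\alpha$ as the restriction of $\partial^\alpha e$ to the
curve. Accordingly, $\partial_i$ acts by shifting the index, and functions on
$U$ act by the Leibniz rule. The Taylor map
$$(F\otimes G)^\natural\to(W\otimes G)[[y-u]],\qquad
e\mapsto\sum e_\alpha(u)(y-u)^\alpha/\alpha!$$
is $\DD_A$-linear. It is injective, for if all $e_\alpha$ vanish at $u$, then
by (\ref{chain}) they vanish there to infinite order.

For a divisor $B=aH+b\Theta$ with $a,b\ge0$, put
$$\Gamma(\F\otimes G,B)=\{e:\ e_\alpha\in H^0(\F(B+|\alpha|\Theta)\otimes G)
\text{ for all }\alpha\}.$$
The operator $\partial_i$ increases $B$ by $\Theta$. Multiplication by a
function in $H^0(\PP^\ell,\OO(B'))$ increases it by $B'$.

\begin{lemma}\label{count}
Replace $A$ by a field containing $\C$. Suppose that $\F$ has rank $\rho$ and
is a subsheaf of $\OO_C(a)^\rho$. Then
$$\dim\Gamma(\F,B)\le(\rho\kappa+o(1))\,(\deg B)^\ell/\ell!$$
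as $\deg B\to\infty$. The error term depends only on $a$, $\rho$, $\ell$, $d$
and $\delta$.
\end{lemma}

\begin{proof}
Let $\K$ be the kernel of $(dy_i):\OO_C^\ell\to\omega_C(2H)$. The gradients of
the affine equations of $C$ give an isomorphism
$\OO_C(1-d)^{\ell-1}\simeq\K$. At infinity this uses the transversality to $H$.

Filter $\Gamma(\F,B)$ by the condition that $e_\alpha=0$ for $|\alpha|<j$. For
such an $e$, equation (\ref{chain}) says that the symmetric tensor
$(e_\alpha)_{|\alpha|=j}$ is killed by contraction with the tangent line of
$C$. So it is a section of $\mathrm{Sym}^j\K\otimes\F(B+j\Theta)$. Hence
$$\dim\Gamma(\F,B)\le\rho\sum_{j\ge0}\binom{j+\ell-2}{\ell-2}\,
h^0\bigl(\OO_C(a+\deg B-j(d-\delta-1))\bigr).$$
Now $h^0(\OO_C(t))$ is zero for $t<0$ and at most $d^{\ell-1}t+1$ otherwise.
Comparing the sum with an integral gives the result.
\end{proof}

Put $B_m=mH+\lfloor\sqrt m\rfloor\Theta$. These divisors eventually exceed any
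given $B$, and $\deg B_m\sim m$. Define
$$\Gamma_m(\F\otimes G)=\{e\in\Gamma(\F\otimes G,B_m)\text{ of size}\le m\},
\qquad \Psi(G)=\bigcup_m\Gamma_m(\F\otimes G).$$
Then $\Psi(G)$ lies in $\cC_A$ and is left exact in $G$. It depends only on
$F$, and not on the extension $\F$.

\begin{proposition}\label{inject}
For every finitely generated $A$-module $G$, the Taylor map induces an injection
$$c_G:\ \Psi(G)\otimes_{A[y]}\Oh\to(W\otimes G)[[y-u]].$$
\end{proposition}

\begin{proof}
The source is left exact in $G$ and the target is exact. So we reduce to
$G=A/\p$, and then to the case where $G=A$ is a domain, with fraction field
$K$. The components $e_\alpha$ of all $e\in\Psi(A)$ generate a subconnection
$F'\subset F_K$, of rank $\rho$ say.

Suppose that $k$ elements of $\Psi(A)$ are independent over $A[y]$. They lie in
$\Gamma(\F_K\cap F',B)$ for some $B$. Their products with the monomials of
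degree at most $m$ give $k\binom{m+\ell}\ell$ independent elements of
$\Gamma(\F_K\cap F',B+mH)$. By Lemma \ref{count} and (\ref{kappa}), we get
$k\le\rho\kappa<\rho+1$.

Thus $\Psi(A)$ is torsion free of rank at most $\rho$. By flatness, the same
holds for the source of $c_A$ over the domain $\Oh$. On the other hand, the
values $e_\alpha(u)=(\partial^\alpha e)_0(u)$ span $F'_u$. So the image of
$c_A$ has rank at least $\rho$, and $c_A$ is injective.
\end{proof}

We call $G$ {\bf admissible} if $c_G$ is bijective. By Nakayama's lemma this
means that the values $e_0(u)$, for $e\in\Psi(G)$, generate $W\otimes G$.

\begin{remark}\label{sub}
A submodule $G'$ of an admissible $G$ is admissible. This follows from left
exactness, since $c_G$ is bijective and $c_{G/G'}$ is injective. When $G=A=\C$,
the same argument shows that admissibility passes from $F$ to its subconnections.
\end{remark}

\subsection{Recovering the $\D$-module}

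\begin{proposition}\label{recover}
The module $A$ is admissible if and only if $F\simeq F(M)$ for a family $M$
over $\Spec A$. In that case $N(M)=\Psi(A)$.
\end{proposition}

\begin{proof}
Let $\rho$ be the rank of $F$, and suppose that $F=F(M)$. Write $N(M)[1/f]$ as
a summand of a free module. Lemma \ref{growth} then shows that
$e\mapsto((\partial^\alpha e)|_{C^\circ})$ maps $N(M)$ to $\Psi(A)$. The composite
$$N(M)\otimes\Oh\to\Psi(A)\otimes\Oh\hookrightarrow W[[y-u]]$$
is a surjection between projective modules of rank $\rho$. So both arrows are
bijective. By Lemma \ref{faithful}, $N(M)=\Psi(A)$.

Conversely, let $A$ be admissible and put $N=\Psi(A)$. By Lemma \ref{faithful},
any submodule of $N$ which maps onto $W$ equals $N$. So $N$ is finitely
generated. For an ideal $\mathfrak a\subset A$, the kernel of
$\mathfrak a\otimes N\to N$ vanishes by the same lemma, since $W[[y-u]]$ is
flat over $A$. So $N$ is flat.

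Each fibre $N_t$ is finitely generated and torsion free of rank $\rho$. It
therefore embeds in the direct image of a connection on a dense affine open
set, and is holonomic. By Lemma \ref{faithful} it also embeds in
$F_t^\natural$, and hence so does $N_t[1/f]$.

Suppose that $N_t$ had an irreducible singular hypersurface
$\Delta'\not\subset\Delta$. Take the good filtration $F_j$ defined by a finite
set of generators. Choose $j_0$ such that $F_{j_0}$ contains $\rho$ elements
$n_i$ independent over $\C[y]$, and $F_j/F_{j-1}$ is nonzero at the generic
point of $\Delta'$ for all $j>j_0$. For each such $j$, choose a derivative
$e^{(j)}$ of order $j$ of a generator which is nonzero in this localized
quotient. There is a constant $c$ such that, for all $m$, the space
$\Gamma(\F_t,(m+c)\Theta)$ contains
$$\sum_iH^0(\OO(m\Theta))\,n_i+\sum_{j_0<j\le m}H^0(\OO((m-j)\Theta))\,e^{(j)}.$$
A function which does not vanish identically on $\Delta'$ is a unit at its
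generic point, so it does not kill the class of $e^{(j)}$. The dimension of the
displayed space is therefore at least
$$\rho\frac{(\delta m)^\ell}{\ell!}
+\sum_{j_0<j\le m}\frac{(\delta(m-j))^{\ell-1}}{(\ell-1)!}
\ \sim\ \Bigl(\rho+\frac1\delta\Bigr)\frac{(\delta m)^\ell}{\ell!}.$$
This contradicts Lemma \ref{count} and (\ref{kappa}).

Hence $N=N(M)$ for a family $M$. The map $e\mapsto e_0$ induces a horizontal
map of vector bundles $F(M)\to F$. It is bijective at $u$, and so everywhere.
\end{proof}

\begin{remark}\label{ff}
As $\Psi$ is functorial in the connection, $M\mapsto F(M)$ is fully faithful on
families of degree at most $r$. In particular, the families recovered over
affine open sets of a base glue. By Remark \ref{sub}, the submodules of a
single module $M$ correspond bijectively to the subconnections of $F(M)$.
\end{remark}

\subsection{The connections which come from $\D$-modules}

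Now let the base be any scheme $T$, and let $\F$ have rank $r$. Put
$$p_m=\lfloor(r-\tfrac12)\,m^\ell/\ell!\rfloor .$$
There is an $a$ such that every subsheaf of rank $\rho$ of a fibre $\F_t$
embeds in $\OO_C(a)^\rho$. Also $(r-1)\kappa<r-\frac12$ by (\ref{kappa}). So
Lemma \ref{count} gives an $m_0$ such that
\begin{equation}\label{proper}
\dim\Gamma_m(\F_t\cap F')<p_m
\end{equation}
for all $m\ge m_0$, all $t$, and all proper subconnections $F'\subset F_t$.

The functor $G\mapsto\Gamma_m(\F\otimes G)$ has the form $\Hom(Q_m,G)$ for a
coherent sheaf $Q_m$ on $T$. Indeed, each functor $H^0(\F(B)\otimes G)$ has
this form by EGA III 7.7.6, and the remaining conditions are linear. This gives
a quasi-coherent $Q_m$. For large $j$, the bundle
$\mathrm{Sym}^j\K\otimes\F(B_m+j\Theta)$ has no sections on any fibre. So $e$
is determined by a fixed finite set of its components, and $Q_m$ is coherent.

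Let $\Gr_m\to T$ be the projective scheme of locally free quotients of $Q_m$ of
rank $p_m$. For $h\ge m_0$, let
$$Z_h\subset T$$
be the scheme theoretic image of $\Gr=\coprod_{m_0\le m\le h}\Gr_m$. Its points
are the $t$ with $\dim\Gamma_m(\F_t)\ge p_m$ for some $m$ in this range. For
fixed $m_0$, its formation commutes with flat base change.

\begin{proposition}\label{closed}
A morphism $T'\to T$ factors through some $Z_h$ if and only if
$F_{T'}\simeq F(M)$ for a family $M$ over $T'$.
\end{proposition}

\begin{proof}
Suppose that $F_{T'}\simeq F(M)$. Cover $T'$ by finitely many affine open sets,
on each of which some $\Gamma_{m_1}$ contains elements $e^1,\dots,e^r$ whose
values at $u$ form a basis. The products $(y-u)^\beta e^i$ with
$|\beta|\le m-m_1$ lie in $\Gamma_m$. Their Taylor series show that they are
independent at every point. For large $m$ there are at least $p_m$ of them, so
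they define a lift to $\Gr_m$. Hence $T'$ maps to some $Z_h$.

For the converse, we may take $T=\Spec A$, and we must show that $\OO(Z_h)$ is
admissible. Locally on $\Gr_m$ there are $p_m$ tautological elements of
$\Gamma_m$, independent at every point. By (\ref{proper}), their components
generate the connection at every point. So Nakayama's lemma and Proposition
\ref{recover} give a family $M$ over $\Gr$. Let $E=N(M)[1/f]$, a vector bundle
on $U\times\Gr$, and put $G=H^0(\Gr,\OO)$. This is a finite $A$-module which
contains $\OO(Z_h)$.

The modules $H^i(U\times\Gr,E)$ are coherent on $U\times T$ and carry
integrable connections along $U$. The completion of each along $u$ is therefore
the module of power series over its fibre, so $y-u$ has no higher Koszul
homology on it. Consequently the restriction to $u$,
$$H^0(U\times\Gr,E)\to H^0(\Gr,W\otimes\OO)=W\otimes G,$$
is surjective. As $f(u)\ne0$, it is already surjective on the global sections
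of $N(M)$. Such a section defines an element of $\Psi(G)$, as one sees on a
finite affine cover of $\Gr$. So $G$ is admissible. By Remark \ref{sub}, so is
$\OO(Z_h)$.
\end{proof}

\begin{remark}\label{crit}
If the values at $u$ of $\Gamma_{m_1}(\F_t)$ span $W_t$, the first paragraph
shows that $t\in Z_h$ for an $h$ depending only on $m_0$ and $m_1$.
\end{remark}

\section{Moduli for semistable pre-$\D$-modules}

We fix the degree $r$, a level $(\pi,k)$, and the degree of the bundle $\LL$.
The result of this section is Theorem \ref{main}.

\subsection{Semistability}

\begin{definition}
A pre-$\D$-module $(M,\LL)$ is {\bf semistable} if
$$\deg\LL'/\operatorname{rank}\LL'\le\deg\LL/\operatorname{rank}\LL$$
for every nonzero proper sub pre-$\D$-module $(M',\LL')$. It is {\bf stable} if
the inequality is always strict.
\end{definition}

A semistable object has a Jordan--H\"older filtration with stable quotients of
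the same slope. Two objects are {\bf S-equivalent} if the direct sums of these
quotients are isomorphic.

The pair $(M,\LL)$ is semistable exactly when $(\LL,\nabla)$ is semistable as a
connection with poles on $kD'$. Indeed, a maximal destabilizing subconnection
is unique, hence $\Pi$-stable, and by Remark \ref{ff} it comes from a submodule
of $M$.

\subsection{A local universal family}

Connections with poles on $kD'$ are modules over the ring of differential
operators generated by $T_{C'}(-kD')$. So sections 3 and 4 of [S] apply. For
large $a$, there is a scheme $Q$ which represents semistable $(\LL,\nabla)$ of
the given rank and degree, together with a basis of $H^0(\LL(a))$. The group
$GL(p)$ of changes of basis acts on $Q$ with a quasi-projective good quotient.
When the limit of a point under a one-parameter subgroup exists, the resulting
family over the affine line is the Rees family of a filtration by
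subconnections of the same slope.

The horizontal maps $\gamma^*\LL\to\LL$, for $\gamma\in\Pi$, are represented by
linear schemes over $Q$ ([N2], section 5.1). So the $\Pi$-linearizations are
represented by a scheme $R$ which is affine over $Q$. By Ramanathan's lemma
([Ne], Proposition 3.12), $R$ has a good quotient by $GL(p)$. This quotient is
affine over that of $Q$, hence quasi-projective.

On $C\times R$ we have the vector bundle $\F=(\pi_*\LL)^\Pi$, with a connection
on $C^\circ\times R$. Section 4.3 gives closed subschemes $Z_h\subset R$. They
are invariant under $GL(p)$, since they commute with flat base change.

\begin{definition}
A family of semistable pre-$\D$-modules has {\bf height} $\le h$ if its local
classifying morphisms to $R$ factor through $Z_h$.
\end{definition}

By Proposition \ref{closed} and Remark \ref{ff}, the scheme $Z_h$ carries a
family of pre-$\D$-modules, and the stack of semistable families of height
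$\le h$ is $[Z_h/GL(p)]$.

\subsection{Stability and points of the moduli}

\begin{theorem}\label{main}
Let $X$ be a nonsingular complex projective variety, and $\Lambda\subset T^*X$
any closed conic lagrangian subset. Fix numerical data as above.

(1) For each $h$, the semistable pre-$\D$-modules on $(X,\Lambda)$ of height
$\le h$ have a quasi-projective coarse moduli scheme $\M_h$.

(2) The points of $\M_h$ correspond bijectively to their S-equivalence classes.

(3) A stable object is S-equivalent only to objects isomorphic to it. The
stable objects form an open subscheme of $\M_h$, which is their coarse moduli
scheme.

(4) $\M_h$ is a closed subscheme of $\M_{h+1}$, and every family of semistable
pre-$\D$-modules has finite height.
\end{theorem}

\begin{proof}
Put $\M_h=Z_h/\!/GL(p)$. This is a closed subscheme of $R/\!/GL(p)$. A good
quotient is categorical, which gives (1). Statement (4) follows from
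Proposition \ref{closed}.

The Rees family of a Jordan--H\"older filtration shows that the graded object
lies in the closure of the orbit. In particular it has height $\le h$.
Conversely, by the Hilbert--Mumford theorem, the closed orbit in the closure of
an orbit is reached by a one-parameter subgroup. The corresponding filtration
of $\LL$ is $\Pi$-stable, because the linearization extends to the Rees family.
By Remark \ref{ff}, it is a filtration by sub pre-$\D$-modules of the same
slope. A direct sum of stable objects is isomorphic to its graded object for
any such filtration. So the closed orbits are exactly those of the direct sums
of stable objects, which proves (2).

The first assertion of (3) is immediate. The locus of non-stable points is the
image of finitely many closed subschemes of relative Quot schemes. These
parametrize the quotients of the same slope and smaller positive rank which are
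compatible with $\nabla$ and $\Pi$. So the stable locus is open. By (2), its
orbits are full fibres of $Z_h\to\M_h$. Its image is therefore open, and is its
geometric quotient.
\end{proof}

\section{Canonical lattices and moduli without level structure}

In sections 6.1 and 6.2 we give every holonomic module a semistable lattice. In
section 6.3 we bound the heights of these lattices, and in section 6.4 we
deduce (B) and (C).

\subsection{Split lattices}

Let $L$ be a $\C[[z]]$-lattice in a connection over $\C((z))$. We call $L$
{\bf split} if $L=\bigoplus L_q$, where $q$ runs over $z^{-1}\C[z^{-1}]$ and
$z\partial_z-zq'$ preserves $L_q$. The eigenvalues $\lambda$ of this operator
on $L_q/zL_q$ are the {\bf exponents}. The multiset of pairs $(q,\lambda)$ is
the {\bf type} of $L$. Two lattices are at {\bf distance} $\le a$ if
$z^aL\subset L'\subset z^{-a}L$.

We use two classical consequences of the Hukuhara--Levelt--Turrittin theorem
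(see [P-S], chapter 3).

(a) Pull back a connection of rank at most $r$ by a ramification of order
divisible by $r!$, and choose representatives for $\C/\Z$. Then there is a
unique split lattice with exponents among these representatives. It is an exact
functor of the connection.

(b) Let $L$ and $L'$ be split, and let the real parts of the exponents of $L$
be bounded. Then a bound on the distance from $L$ to $L'$ gives a bound on the
real parts of the exponents of $L'$, and conversely. (A logarithmic lattice has
a basis of generalized eigenvectors of $z\partial_z$, whose eigenvalues are its
exponents.)

\begin{lemma}\label{split}
Let $L$ be a finite projective $A[[z]]$-module with an $A$-linear connection on
$L[1/z]$. The points at which $L$ is split of a given type form a closed set.
Over this set, with its reduced structure, the decomposition
$L=\bigoplus L_q$ exists in the family.
\end{lemma}

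\begin{proof}
Use induction on the largest pole order $j$ of the given $q$. It is a closed
condition that $z^{j+1}\partial_z$ preserve $L$. If $j=0$, it remains only to
prescribe its characteristic polynomial on $L/zL$.

If $j>0$, this endomorphism of $L/zL$ must have a given characteristic
polynomial and be killed by a given square-free polynomial. These conditions
are closed. Where they hold, the usual splitting lemma lifts the eigenspaces
uniquely to summands of $L$ stable under $z^{j+1}\partial_z$. Its proof inverts
only differences of eigenvalues, so it works over any base and commutes with
base change. Subtract the leading term of $q$ on each summand, and apply the
inductive hypothesis.
\end{proof}

\subsection{The canonical lattice}

\begin{definition}
The {\bf formal type} of $M$ is the collection of isomorphism classes of the
semisimplifications of the formal completions of $F(M)$ at the points of $D$.
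\end{definition}

Let $\sigma\ge2$ be the number of points of $D$. The loops around them span a
direct summand $\Z^{\sigma-1}$ of $H_1(C^\circ,\Z)$. So for each $\nu$ we can
fix a cover $\pi_\nu$ with group $(\Z/\nu)^{\sigma-1}$, ramified to order $\nu$
at every point of $D$.

Let $M$ have degree $r$. After ramification of order $r!$, the connection
$F(M)$ has $r\sigma$ exponents modulo $\Z$. By Dirichlet's approximation
theorem, there is a multiple $\nu$ of $r!$, with
$\nu\le r!\,(r\sigma+1)^{r\sigma}$, such that all exponents of $\pi_\nu^*F(M)$
have representatives with
\begin{equation}\label{small}
|\re\lambda|<1/(r\sigma).
\end{equation}
Take the least such $\nu$. It depends only on the formal type. By (a), there is
a unique extension $\LL(M)$ of $\pi_\nu^*F(M)$ which is split at $D'$ with
exponents satisfying (\ref{small}). It is $\Pi$-equivariant by uniqueness. We
call it the {\bf canonical lattice}.

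Its poles are uniformly bounded. Indeed, let $t$ be a parameter at a point of
$D$ of multiplicity $a$, and let $e$ run over generators of $N(M)$. By Lemma
\ref{growth}, the sections $t^{a|\alpha|}e_\alpha$ span a lattice. By
(\ref{chain}), it is stable under $t^{a+2}\partial_t$. So the slopes are at
most $a+1$, and $(M,\LL(M))$ is a pre-$\D$-module of level
$(\pi_\nu,\ \nu(\deg D+1)+1)$.

\begin{proposition}\label{semistable}
For every submodule $M'\subset M$, the lattice induced by $\LL(M)$ has degree
zero. Thus $(M,\LL(M))$ is semistable, and its Jordan--H\"older filtrations are
those of $M$. It is stable if and only if $M$ is simple.
\end{proposition}

\begin{proof}
By (a), the induced lattice $\LL'$ is split with exponents satisfying
(\ref{small}). Choose one point of $D'$ over each point of $D$, and let $\tau$
be the sum of the exponents of $\LL'$ at these points. The residue theorem
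gives $\deg\LL'=-(|\Pi|/\nu)\tau$. Modulo $\Z$, the number $\tau$ is $\nu$
times the sum of the residues of $\det F(M')$ on $C$. So $\tau$ is an integer.
By (\ref{small}), we have $|\re\tau|<1$, and hence $\tau=0$.
\end{proof}

\subsection{Boundedness of the height}

Recall that a meromorphic connection with poles on a normal crossing divisor
$x_1\cdots x_j=0$ which is {\bf good} has the following form at each point.
After completion and extraction of roots of the $x_i$, it is a sum
$\bigoplus\exp(\varphi)\otimes R_\varphi$. Here $R_\varphi$ is regular, and
$\varphi$ is zero or a unit times a nonconstant monomial in the $x_i^{-1}$. Its
{\bf Deligne--Malgrange lattice} consists of the Galois invariants in the sum
of the Deligne lattices. By Kedlaya [Ke] and Mochizuki [Mo1], every algebraic
connection becomes good on a suitable compactification. We need the following
uniform version.

\begin{theorem}[Mochizuki {[Mo2]}, Theorem 1.11]\label{mochizuki}
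Let $H_0$ be a simple normal crossing divisor in a smooth projective variety
$P_0$, and fix $r$ and $a$. There exist a variety $S$, a smooth projective
family $\widehat P\to S$, and an $S$-morphism $\widehat P\to P_0\times S$. The
inverse image $\widehat H$ of $H_0$ is a relative normal crossing divisor,
outside which the morphism is an isomorphism. There is also a relative good
meromorphic connection $\mathcal V$ on $(\widehat P,\widehat H)$, with a
coherent lattice $\widehat E$, having the following property.

Take any meromorphic connection of rank $\le r$ on $(P_0,H_0)$ which has a
lattice with poles of order $\le a$. Then for some $s\in S$ its pullback to
$\widehat P_s$ is $\mathcal V_s$, and $\widehat E_s$ is the Deligne--Malgrange
lattice of this pullback.
\end{theorem}

\begin{proposition}\label{bounded}
The heights of the pre-$\D$-modules $(M,\LL(M))$, for $M\in\Hol(\Lambda)$ of
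degree $r$, are bounded.
\end{proposition}

\begin{proof}
Put $g=y_1f$ and $U'=\{g\ne0\}\subset Y$. The module $N(M)[1/g]$ is $y_1^{1/3}$
times the pullback of a connection on the image of $U'$ in $\PP(Y)$. The
lattices in the proof of Lemma \ref{growth} can be taken graded, and extend
reflexively from codimension one. They give this connection a lattice with
uniformly bounded poles on $\PP(Y)$, and hence on a fixed log resolution $P_0$.

Apply Theorem \ref{mochizuki}. Let $S_1\subset S$ be the set of points it
provides for our modules, and write $M_s$ for the module at $s\in S_1$. By
noetherian induction, we may assume that $S=\Spec A$ is integral and that $S_1$
is Zariski dense. We may also shrink $S$, or pass to an integral finite cover,
finitely many times. Let $K$ be an algebraic closure of the fraction field of $A$.

From $\mathcal V$ we get a connection $E$ on $U'\times S$, with
$E_s=N(M_s)[1/g]$ for $s\in S_1$. The operator $\epsilon$ is semisimple on $E$,
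with eigenvalues in $\frac13+\Z$. Choose finitely many generators $e_i$ of $E$
as an $\OO$-module.

\medskip\noindent{\sl Step 1: exponents along curves.}
Let $\gamma$ be a punctured germ of an algebraic curve in $U'_K$, with its
parameter replaced by an $r!$-th root $z$. We may assume that $\gamma$ is
defined over $A$, and that its projection extends to $\widehat P$ with constant
order of contact with $\widehat H$. We claim that, for $s\in S_1$, the lattice
spanned by the $\gamma^*e_i$ is at bounded distance from the split lattice with
exponents in $0\le\re\lambda<1$.

It suffices to prove this for the lattice spanned by $\gamma^*\widehat E_s$.
After extracting roots of the $x_i$, the pullback of $\widehat E_s$ lies
between the sum of the Deligne lattices and $x_1\cdots x_j$ times that sum. The
sum pulls back to a split lattice on a ramified cover of the germ. Measured in
the parameter $z$, its exponents have real parts bounded by the order of
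contact. The claim now follows from (b).

It follows that each exponent $\lambda\in K$ of $\gamma^*E$, viewed as a
function on $S$, has bounded real part on $S_1$. Indeed, a split lattice over
$K[[z]]$ is defined over $A$ after enlarging $A$. Its fibres are split with
exponents $\lambda(s)$, by the recursion of Lemma \ref{split}, once the nonzero
differences of coefficients of the $q$ are inverted. These fibres are at
bounded distance from the span of the $\gamma^*e_i$, so (b) applies.

Let $\mathfrak E\subset K$ be the $\Q$-span of $1$ and of the exponents along
all such germs.

\medskip\noindent{\sl Step 2: the Bernstein polynomial.}
We follow Kashiwara's method of reading its roots on a resolution. Put
$L_j=\sum_i\DD_K[w]\,e_ig^{w+j}$, and let $b(w)$ be the minimal polynomial of
$w$ on $L_0/L_1$. It exists because $E_K$ is holonomic. We show that its roots
lie in $\mathfrak E$.

Let $c\notin\mathfrak E$. Take a proper modification of $Y_K$, an isomorphism
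over $U'_K$, on which $E_K$ is good. At a boundary point, after completion and
ramification, $E_Kg^c$ is a successive extension of rank one modules with
generators $v=x^\mu\exp(\varphi)$. Testing on monomial germs shows that the
residual eigenvalues of $E_K$ lie in $\mathfrak E$. Since $g$ vanishes on every
boundary component, no $\mu_i$ is an integer.

A submodule which contains some $x^av$ contains all monomial multiples of $v$.
For if $\varphi$ has a pole along $x_i$, then $x_i\partial_i$ multiplies $x^av$
by a unit times the monomial of $\varphi$. This lowers at will the exponents of
all such variables. Any other exponent is then lowered by $\partial_i$, because
$a_i+\mu_i\neq0$.

So the direct image of $E_Kg^c$ on the modification has no nonzero quotient
supported on the boundary. The same holds for the dual connection. Hence the
$!$-extension and the $*$-extension of $E_Kg^c$ coincide there, and by proper
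direct image they coincide on $Y_K$. In particular, the elements $e_ig^{c+1}$
generate $E_Kg^c$ over $\DD_K$.

Suppose now that such a $c$ is a root of $b$. We may assume that
$c-1,c-2,\dots$ are not roots. Then $L_0=E_K[w]g^w$ after localization at
$w=c$. Hence the quotient of $E_Kg^c$ by the submodule generated by the
$e_ig^{c+1}$ is $(L_0/L_1)/(w-c)$. This is nonzero, a contradiction.

\medskip\noindent{\sl Step 3: a family of $\D$-modules.}
We may assume that $b$ and its functional equations are defined over $A$. By
Steps 1 and 2, there is a $j_0$ such that $b(j)\in A$ vanishes at no point of
$S_1$ for any integer $j$ with $|j|\ge j_0$. Put
$N_j=\sum_i\DD_A\,g^je_i\subset E$, so that $b(j)N_j\subset N_{j+1}$. Over the
local ring of any $s\in S_1$, we then have
$$N_j=N_{j_0}\ \text{ for }j\ge j_0,\qquad N_{-j_0}=E .$$

Shrink $S$ so that $N_{j_0}$ and $N_{-j_0}/N_{j_0}$ are flat. For $s\in S_1$,
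the fibre $(N_{j_0})_s$ then embeds in $E_s$, and it is generated by the
$g^je_i$ for any $j\ge j_0$. For large $j$ these elements lie in $N(M_s)$. They
generate it, since the quotient is a torsion object of $\cC_\C$. So
$(N_{j_0})_s=N(M_s)$.

For each generator $q$ of $I$, the fibres of $N_{j_0}[q^{-1}]$ vanish on the
dense set $S_1$. By generic freeness, this module vanishes after shrinking.
Hence $N_{j_0}\in\cC_A$. By generic freeness for $\gr N_{j_0}$, after shrinking
again, $N_{j_0}$ is the transform of a family of degree $r$ over $S$.

\medskip\noindent{\sl Step 4: conclusion.}
After shrinking, the connection of this family on $C^\circ\times S$ extends to
a vector bundle $\F$ on $C\times S$. By Proposition \ref{recover}, the values
at $u$ of some $\Gamma_m(\F)$ generate the fibre. Apply Step 1 to the germs of
$C$ at the points of $D$. It shows that, for $s\in S_1$, the lattice $\F_s$ is
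at bounded distance from $(\pi_*\LL(M_s))^\Pi$. So the hypothesis of Remark
\ref{crit} holds for the latter lattices, with an $m_1$ independent of $s$.
Only finitely many levels occur, and so the heights are bounded.
\end{proof}

\subsection{Modules of fixed formal type}

\begin{lemma}\label{family}
Let $M$ be a family over a reduced scheme $T$, all of whose fibres have the
same formal type. Then the canonical lattices of the fibres form a family of
pre-$\D$-modules over $T$.
\end{lemma}

\begin{proof}
Such a family is unique if it exists, so we may take $T$ affine. Write
$F'=\pi_\nu^*F(M)$ as a direct summand of $\OO^a$ on $(C'-D')\times T$. For
$j\ge0$, consider the Quot scheme of subsheaves $\LL\subset\OO_{C'}(jD')^a$ of
rank $r$ and degree $0$. In its product with $T$, it is a closed condition that
$\LL$ contain $F'$ off $D'$. They are then equal off $D'$, as $F'$ is a
subbundle of the same rank. By Lemma \ref{split}, it is a further closed
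condition that $\LL$ be split of the canonical type. Let $T_j$ be the resulting
reduced scheme, which is projective over $T$.

Over an Artin $\C$-algebra, a point of $T_j$ gives a split lattice of the
underlying connection over $\C$, with exponents satisfying (\ref{small}). Such
a lattice is unique. So $T_j\to T$ is a proper monomorphism, that is, a closed
immersion. The $T_j$ increase with $j$ and contain every point of $T$. Since
$\C$ is uncountable and $T$ is reduced, $T_j=T$ for some $j$. The resulting
bundle is $\Pi$-equivariant by uniqueness.
\end{proof}

\begin{theorem}\label{second}
Let $X$ be a nonsingular complex projective variety, $\Lambda\subset T^*X$ any
closed conic lagrangian subset, and $r\ge1$.

(1) Every module $M\in\Hol(\Lambda)$ of degree $r$ underlies a semistable
pre-$\D$-module, which is stable if and only if $M$ is simple. These can all be
chosen in finitely many of the moduli schemes of Theorem \ref{main}.

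(2) Fix a formal type $\theta$. The families of modules of type $\theta$ over
reduced schemes have a reduced quasi-projective coarse moduli scheme
$\M(\theta)$. It is closed in one of the schemes in (1).

(3) The points of $\M(\theta)$ are the isomorphism classes of semisimple
modules of type $\theta$, and a module is sent to its semisimplification. The
simple modules form an open subset.
\end{theorem}

\begin{proof}
Statement (1) follows from Propositions \ref{semistable} and \ref{bounded}, and
the bound on $\nu$.

For (2), take the level determined by $\theta$, and take $h$ as in Proposition
\ref{bounded}. By Lemma \ref{split}, the points of $Z_h$ at which $\LL$ is
split of the canonical type form a closed set. On this set, the generalized
$\lambda$-eigenspaces in $L_q/zL_q$ form vector bundles. The stabilizer of $q$
in the inertia group acts on them. These representations of finite groups are
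locally constant, and they determine the formal type on $C$. So the canonical
lattices of modules of type $\theta$ form a closed invariant subset $Z(\theta)$
of $Z_h$. Give it the reduced structure, and put
$$\M(\theta)=Z(\theta)/\!/GL(p).$$

By Lemma \ref{family}, every family of type $\theta$ over a reduced scheme is
locally induced from $Z(\theta)$. Isomorphisms of modules preserve canonical
lattices, so the classifying morphisms are unique up to $GL(p)$. This proves (2).

The semisimplification of a module has the same formal type. By (a), its
canonical lattice is the associated graded lattice. So (3) follows from
Proposition \ref{semistable} and Theorem \ref{main}.
\end{proof}

\section*{References}\addcontentsline{toc}{section}{References}
\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

[B] Brylinski, J.-L.: Transformations canoniques, dualit\'e projective,
th\'eorie de Lefschetz, transformations de Fourier et sommes
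trigonom\'etriques. Ast\'erisque 140--141 (1986).

[B-C] Bost, J.-B. and Charles, F.: Quasi-projective and formal-analytic
arithmetic surfaces. arXiv:2206.14242.

[D-E] D'Agnolo, A. and Eastwood, M.: Radon and Fourier transforms for
$\D$-modules. Adv. Math. 180 (2003).

[G-M-V] Gelfand, S., MacPherson, R. and Vilonen, K.: Perverse sheaves and
quivers. Duke Math. J. 83 (1996).

[H-P-T] Haine, P., Porta, M. and Teyssier, J.-B.: The derived moduli of
perverse sheaves. arXiv:2606.27790.

[H-T] Hu, H. and Teyssier, J.-B.: Cohomological boundedness for flat bundles on
surfaces and applications. arXiv:2204.14230.

[H-T-T] Hotta, R., Takeuchi, K. and Tanisaki, T.: {\sl $\D$-modules, perverse
sheaves, and representation theory}. Birkh\"auser (2008).

[I-S] Inaba, M. and Saito, M.-H.: Moduli of unramified irregular singular
parabolic connections on a smooth projective curve. Kyoto J. Math. 53 (2013).

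[Ke] Kedlaya, K.: Good formal structures for flat meromorphic connections, II:
excellent schemes. J. Amer. Math. Soc. 24 (2011).

[La] Lampetti, E.: Good moduli for moduli of objects. arXiv:2510.23835.

[M-S] Miller, E. and Sturmfels, B.: {\sl Combinatorial commutative algebra}.
Springer (2005).

[Mo1] Mochizuki, T.: Wild harmonic bundles and wild pure twistor $\D$-modules.
Ast\'erisque 340 (2011).

[Mo2] Mochizuki, T.: Algebraic integrable connections with bounded
irregularity. arXiv:2603.02750.

[Ne] Newstead, P. E.: {\sl Introduction to moduli problems and orbit spaces}.
TIFR (1978).

[N1] Nitsure, N.: Moduli of semistable logarithmic connections. J. Amer. Math.
Soc. 6 (1993).

[N2] Nitsure, N.: Moduli of regular holonomic $\D$-modules with normal crossing
singularities. arXiv:alg-geom/9703012.

[N3] Nitsure, N.: Moduli of regular holonomic $\D_X$-modules with natural
parabolic stability. Adv. Stud. Pure Math. 45 (2006).

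[N-S] Nitsure, N. and Sabbah, C.: Moduli of pre-$\D$-modules, perverse sheaves
and the Riemann--Hilbert morphism I. Math. Ann. 306 (1996).

[P-S] van der Put, M. and Singer, M.: {\sl Galois theory of linear differential
equations}. Springer (2003).

[S] Simpson, C.: Moduli of representations of the fundamental group of a smooth
projective variety I. Publ. Math. IH\'ES 79 (1994).

\end{document}
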